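\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newcommand{\on}{\operatorname}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\Hilb}{\on{Hilb}}
\newcommand{\Quot}{\on{Quot}}
\newcommand{\SES}{\on{SES}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\ul}{\underline}

\title{The cohomological Hall algebra of an arithmetic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

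\begin{document}

\begin{abstract}
Let $X$ be a regular two-dimensional scheme, quasi-projective over the Witt vectors of an algebraically closed field of characteristic $p$, with arbitrary special fibre. We construct a Hall multiplication on the Borel--Moore homology $R(X)$ of the perfect stack of finite length sheaves on $X$. This gives a mixed characteristic version of the Hecke algebra of Kapranov and Vasserot. We prove a Poincar\'e--Birkhoff--Witt theorem for it. For projective $X$ we identify $R(X)$ with the enveloping algebra of an explicit Lie superalgebra, whose bracket is given by the intersection form of the special fibre. We also prove the theorems of G\"ottsche and Nakajima on the size and generators of the homology for the Witt vector Hilbert schemes of $X$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

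\subsection{Motivation}
Hecke operators for $GL_n$ over a global field come from the Hall algebra of finite modules over a one-dimensional ring. Kapranov and Vasserot \cite{KV} proposed to build a two-dimensional theory on the same pattern. For a smooth complex surface $S$ they defined a cohomological Hall algebra (COHA), and they singled out its part $R(S)$, made of sheaves of finite length, as the Hecke algebra of $S$.

Their construction belongs to the function field side of the subject. On the number field side the two-dimensional objects are arithmetic surfaces, and a typical sheaf of finite length is a finite module over $\mathbb Z_p[[T]]$. Three ingredients of \cite{KV} are then missing. Such modules are not classified by an algebraic stack in the usual sense. Their Ext groups are not vector spaces, so there is no obstruction theory. Finally, the surface has no product with itself over a ground field, and so no two-dimensional factorization structure. In this paper we construct the Hecke algebra of an arithmetic surface and compute it.

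\subsection{Description of the results}
Let $k$ be an algebraically closed field of characteristic $p$ and $W=W(k)$. An \emph{arithmetic surface} is a flat quasi-projective $W$-scheme $X$ which is regular of pure dimension $2$. Its special fibre $X_k$ may be singular, reducible and non-reduced. Regular models of curves over ramified extensions of $W$ are included.

Sheaves of length $n$ on $X$ form a stack $\Coh^n(X)$ on perfect $k$-algebras. We make
\[
R(X)=\bigoplus_{n\ge0}H^\BM_\bullet(\Coh^n(X),\mathbb Q_\ell)
\]
into an associative algebra (Theorem \ref{thm:alg}). It acts on the homology of the Hilbert schemes $\Hilb^n(X)$. These are perfect varieties whose points are all the ideals of colength $n$ in $\Oc_X$, whether or not they contain $p$.

Sheaves supported at one point give classes $D_{n,i}(\alpha)\in R(X)$, for $n\ge1$, $i\ge0$ and $\alpha\in H^\BM_\bullet(X_k)$. Theorem \ref{thm:pbw} says that they are Poincar\'e--Birkhoff--Witt generators. The main result, Theorem \ref{thm:env}, says that for projective $X$ a complete set of relations is
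\[
[D_{m,i}(\alpha),D_{n,j}(\beta)]=(in-jm)\,D_{m+n,\,i+j-1}(\alpha\cdot\beta),
\]
where $\alpha\cdot\beta$ is the intersection product of vertical divisors on $X$. So $R(X)$ depends only on the Betti numbers and the intersection form of the special fibre. Theorem \ref{thm:hilb} says that the operators $D_{n,0}(\alpha)$ generate the homology of the Hilbert schemes freely.

\subsection{Role of the deformation to equal characteristic}
Near a closed point, $X$ is the hypersurface $p=t$ in a smooth $W$-scheme $Z$ of relative dimension $2$. The hypersurfaces $p=[u]t$, with $[u]$ a Teichm\"uller representative, join it to the smooth surface $Z_k$. This family has no useful symmetry, but an explicit stratification shows that the homology of the stacks of punctual sheaves is locally constant in it. The deformation is only local on $X$. We carry it out simultaneously at all points of $X_k$, and this is enough to compute commutators. The intersection form then appears as the Thom class of a point in $Z_k$.

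\subsection{Limits of the results}
We treat only sheaves of finite length. We do not construct the arithmetic COHA of sheaves with one- or two-dimensional support, and we prove no reciprocity law. The paper thus falls short of a theory of automorphic forms on arithmetic surfaces: it supplies the Hecke algebra. The structure of the algebra over $\C$ is used as an input.

\subsection{Relation to other work}
The Hall product and the generators follow \cite{KV}. For complex surfaces the algebra was computed by Davison \cite{D} for $\A^2$, and by Mellit, Minets, Schiffmann and Vasserot \cite{MMSV} for surfaces with pure cohomology. We use \cite{MMSV} only to evaluate certain universal constants. The use of a Hall algebra of sheaves on a coarse moduli space is due to Davison and Meinhardt \cite{DM}. Over a field, Theorem \ref{thm:hilb} goes back to \cite{ES,GS,Gr,N}.

Perfect moduli of Witt vector modules come from Zhu \cite{Z} and Bhatt--Scholze \cite{BS}. The idea of joining mixed and equal characteristic in a family over a perfect base was used by Bando \cite{Ba} for affine Grassmannians, that is, in dimension one. Our stratification adapts the Jordan stratification of Schiffmann \cite{S}. The number of ideals of given colength in a two-dimensional regular local ring with finite residue field was found by Lustig \cite{L}.

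\subsection{Structure of the paper}
In \S\ref{sec:gen} we collect facts on perfect stacks and Witt vector modules. In \S\ref{sec:vir} we define virtual pullbacks for complexes of such modules. The algebra and its action are constructed in \S\ref{sec:coha}. The local algebra is computed in \S\ref{sec:loc} and the global one in \S\ref{sec:glob}.

\section{Generalities on perfect stacks}\label{sec:gen}

\subsection{Varieties, stacks and homology}
We fix $\Lambda=\mathbb Q_\ell$, $\ell\neq p$, and trivialize Tate twists. The letter $A$ denotes a perfect $k$-algebra. A \emph{variety} is the perfection of a quasi-projective $k$-scheme. A proper morphism of varieties which is bijective on $k$-points is a universal homeomorphism, hence an isomorphism \cite[\S3]{BS}.

A morphism $f$ of varieties is \emph{cohomologically smooth} if it is universally locally acyclic and $f^!\Lambda$ is invertible. Let $B$ be an \'etale stack on perfect $k$-algebras with quasi-affine diagonal. An \emph{$m$-approximation} of $B$ is a cohomologically smooth surjection from an affine variety whose fibres have no reduced cohomology in degrees $\le m$. We call $B$ simply a \emph{stack} if it has $m$-approximations for all $m$. By Jouanolou's trick it is enough to find approximations by arbitrary varieties.

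The six operations extend to stacks by descent along cohomologically smooth covers \cite[\S\S3--4]{HM}. For $q:V\to B$ the complex $q_!\Lambda$ is bounded above, has constructible cohomology and commutes with base change. In any given range of degrees it is computed on approximations. We put
\[
H_j(V/B)=\Hom(q_!\Lambda[j],\Lambda),\qquad H^\BM_j(V)=H_j(V/\Spec k).
\]
These groups form a bivariant theory: classes can be composed, pulled back along any base change, pushed forward along proper maps, and capped with cohomology classes. For fixed $j$, pullback to an $m$-approximation of $B$ is an isomorphism on $H_j(V/B)$ when $m\gg0$.

\subsection{Finite Witt vector modules}
A \emph{finite module} over $A$ is a finitely presented $W(A)$-module of projective dimension $\le1$ killed by a power of $p$. Such modules are stable under base change, which involves no higher Tor, and their fibres have locally constant length. They are closed under extensions and kernels of surjections. Finite modules killed by $p$ are the same as vector bundles on $\Spec A$. We need the following results of Bhatt and Scholze \cite[\S5, \S8]{BS}.

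\begin{thm}\label{thm:BS}
{\rm(a)} The functor of finite quotients of $W(A)^r$ of length $n$ is a projective variety.

{\rm(b)} Finite modules have a functorial determinant line bundle $\det$, multiplicative in short exact sequences and equal to the usual one on vector bundles.
\end{thm}

\begin{lem}\label{lem:fin}
Let $M$ be a finite module of length $n$ on a variety $B$.

{\rm(a)} The functor of sections of $M$ is represented by an affine, cohomologically smooth morphism $f:\ul M\to B$. There is a canonical isomorphism $f_!\Lambda[2n]\to\Lambda$, called the trace. Traces commute with base change and are multiplicative in short exact sequences.

{\rm(b)} Let $\phi:M'\to M$ be a map of finite modules. The length of the cokernel of $\phi$ on the fibres is upper semicontinuous. If it is constant, then the kernel, image and cokernel of $\phi$ are finite.
\end{lem}

\begin{proof}
(a) Locally, $M$ is the cokernel of an injective endomorphism $\psi$ of $W(A)^r$. If $p^NM=0$, then $M=\on{Tor}_1(M,W_N(A))=\ker(\psi\bmod p^N)$, and this remains true after base change. So $\ul M$ is a closed subgroup of the perfect affine space $W_N^r\times B$. In particular the vanishing of a section is a closed condition. Hence the finite quotients of $M$ of a given length, and the composition series of $M$, form projective varieties over $B$.

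The surjection $W_N^r\times B\to\ul M$ has a section, obtained by lifting the tautological element. Thus $f$ is locally a retract of an affine space, and so it is universally locally acyclic.

The variety of composition series is proper over $B$. Its fibres are connected, being towers of proper maps whose fibres are projective spaces. Over this variety $\ul M$ is an iterated torsor under line bundles, which gives a trace. The trace descends to $B$ by connectedness, and it is multiplicative by construction. The adjoint map $\Lambda[2n]\to f^!\Lambda$ is an isomorphism on the fibres, hence everywhere by local acyclicity.

(b) The quotients of $M$ of length $m$ which kill the image of $\phi$ form a projective variety over $B$. Its image is the locus where the cokernel has length $\ge m$. If the length is $m$ everywhere, this variety maps bijectively to $B$, hence isomorphically. We get a finite quotient $M\to Q$. The map $M'\to\ker(M\to Q)$ is onto by Nakayama's lemma, and the claim follows.
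\end{proof}

Torsors under $\ul M$ inherit the trace. A section $c:B\to\ul M$ has a \emph{Thom class} in $H_{-2n}(B/\ul M)$, the unique class whose composite with the trace is $1$. The normalization matters here, since Frobenius is an automorphism of the perfect affine line which multiplies the trace by $p$.

\section{Torsion complexes and virtual pullbacks}\label{sec:vir}

\subsection{Torsion complexes}
A \emph{torsion complex} over $A$ is a perfect complex $K$ of $W(A)$-modules with $K[1/p]=0$. On a stack we take compatible systems of these. We say that $K$ has \emph{amplitude} $[a,b]$ if each fibre $K\otimes^L_{W(A)}W(\kappa)$, with $\kappa$ a perfect field, has cohomology only in these degrees. Let $\chi(K)$ be the alternating sum of the lengths of this cohomology. A torsion complex of amplitude $[0,0]$ has Tor-amplitude $[-1,0]$, so it is a finite module.

A \emph{presentation} of a complex of amplitude $[a,b]$ is a complex of finite modules in degrees $[a,b]$ which represents it.

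\begin{lem}\label{lem:pres}
Consider torsion complexes of amplitude $[a,b]$ on an affine variety. Each has a presentation. Each isomorphism is a composite of termwise surjective quasi-isomorphisms of presentations and their inverses. Each exact triangle comes from a termwise exact sequence of presentations.
\end{lem}

\begin{proof}
For finite $M,M'$ and $i>0$, any class in $\on{Ext}^i_{W(A)}(M,M')$ dies under a surjection $W_N(A)^r\to M$ with $N\gg0$. So the bounded derived category of the exact category of finite modules embeds fully faithfully in $D(W(A))$.

If $K$ has amplitude $[a,b]$ with $b>a$, choose a map $W_N(A)^r[-b]\to K$ which is onto on $H^b$. Its cone has amplitude $[a,b-1]$. By induction, the image of the embedding consists of all torsion complexes. This proves the three statements if we allow complexes of finite modules in arbitrary degrees.

It remains to apply $\tau_{\le b}$ and $\tau_{\ge a}$. On complexes of amplitude $[a,b]$ these truncations preserve termwise exact sequences. The new term in degree $b$ is an iterated kernel of surjections, and the new term in degree $a$ is a torsion complex of amplitude $[0,0]$. So both are finite.
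\end{proof}

\subsection{Virtual classes}
Let $K$ be a torsion complex of amplitude $[-1,1]$ on a stack $B$ and let $c$ be a section of $K[1]$. Denote by $V(K,c)\to B$ the stack of null-homotopies of $c$. Given a triangle $K'\to K\to K''$, let $c''$ be the image of $c$. On $V(K'',c'')$ the section $c$ has a tautological lift $c'$ to $K'[1]$, and $V(K,c)=V(K',c')$.

\begin{prop}\label{prop:vir}
There are classes $[K,c]\in H_{2\chi(K)}(V(K,c)/B)$ with the following properties.

{\rm(a)} They are compatible with base change and with isomorphisms of pairs $(K,c)$, and $[0,0]=1$.

{\rm(b)} For a triangle of complexes of amplitude $[-1,1]$ we have $[K,c]=[K',c']\circ[K'',c'']$.

{\rm(c)} If $K$ has amplitude $[-1,0]$, then $[K,c]:q_!\Lambda[2\chi(K)]\to\Lambda$ is an isomorphism.
\end{prop}

\begin{proof}
Suppose first that $B$ is an affine variety. Choose a presentation $U$ and represent $c$ by an element of $U^1$. Then
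\[
V(K,c)=\widetilde V/\ul U^{-1},\qquad \widetilde V=\{u\in\ul U^0:\ du=c\}.
\]
Pull back the Thom class of $c$ along $d$ and compose it with the trace of $\ul U^0$. This gives a class in $H_\bullet(\widetilde V/B)$. The trace of the torsor $\widetilde V\to V(K,c)$ is an isomorphism, so our class is the composite of this trace with a unique class $[U,c]$. The construction commutes with base change and satisfies (c). Translation by $u\in U^0$ identifies $[U,c]$ with $[U,c+du]$.

Let $0\to U'\to U\to U''\to0$ be termwise exact. By Lemma \ref{lem:fin}(a), each of the three ingredients of $[U,c]$ is the composite of the corresponding ingredients for $U'$ and $U''$. For the Thom class, one factors the section $c$ through the fibre of $\ul U^1\to\ul U''^1$ over $c''$. The Thom class of $U''^1$ and the trace of $U'^0$ can be interchanged, since they are pulled back from the two sides of a Cartesian square. This proves (b) for presentations.

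An acyclic presentation is an extension of two complexes of the form $M\xrightarrow{\,\mathrm{id}\,}M$, whose classes are $1$. Hence a termwise surjective quasi-isomorphism preserves the class. By Lemma \ref{lem:pres}, the class depends only on $(K,c)$ and satisfies (a) and (b).

For a stack $B$ we define the class on an $m$-approximation $B'$ with $m\gg0$. For any affine variety $T\to B$, its pullback to $T$ is the class already defined, as one sees on an approximation of $T\times_BB'$. All the assertions follow.
\end{proof}

If $K$ is a complex of vector bundles and $c=0$, composition with $[K,0]$ is the virtual pullback of \cite[\S3]{KV}.

\section{The COHA of an arithmetic surface}\label{sec:coha}

\subsection{Families of surfaces}
We need families which contain surfaces of both mixed and equal characteristic.

\begin{defi}\label{def:fam}
Let $B=\Spec A$ be an affine variety. A \emph{family of surfaces} over $B$ is a quasi-projective derived $W(A)$-scheme $X$ of the following local form. It is open in the derived zero locus of polynomials $g_1,\dots,g_{N-1}$ in $\A^N_{W(A)}$, and at each $k$-point $z$ the $g_i$ are linearly independent in $\m_z/\m_z^2$. Here $\m_z$ is the maximal ideal of $z$ in the fibre $\A^N_W$. We write $Y$ for the perfection of the special fibre $X\otimes_{W(A)}A$.
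\end{defi}

The independence condition is open on $Y$: it is a rank condition on the regular functions $\partial_jg_i(z)$ and $g_i([z])/p\bmod p$. It implies that the fibres of $X$ are regular of dimension $2$ at the closed points of their special fibres. Arithmetic surfaces and smooth surfaces over $k$ are both families over a point.

\subsection{The stack of sheaves}
For an $A$-algebra $A'$, let $\Coh^n(X)(A')$ be the groupoid of finitely presented sheaves $F$ on $X\otimes_{W(A)}W(A')$, with support finite over $W(A')$, such that $\Gamma(F)$ is a finite module of length $n$. Let $\Quot^n_r(X)$ classify surjections $\Oc^r\to F$, and put $\Hilb^n(X)=\Quot^n_1(X)$.

\begin{prop}\label{prop:coh}
{\rm(a)} $\Quot^n_r(X)$ is a variety, projective over $B$ if $X$ is projective.

{\rm(b)} $\Coh^n(X)$ is a stack, and the support cycle defines a morphism $\pi:\Coh^n(X)\to\Sym^nY$.

{\rm(c)} For families of sheaves $E,F$ as above, $\RHom_X(F,E)$ is a torsion complex of amplitude $[0,2]$ with $\chi=0$. It commutes with base change.
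\end{prop}

\begin{proof}
(a) The definitions make sense for $\PP^N_W$ in place of $X$. Lying on $X$ is a locally closed condition, so we may treat $\PP^N_W$.

On an affine chart, let $S_m$ be the module of polynomials of degree $\le m$. For a quotient $F$ of length $n$, the map $S_{n-1}^r\to F$ is onto on fibres, hence onto. So $F$ amounts to a finite quotient of $S_n^r$ such that $S_{n-1}^r\to F$ is onto and the coordinates induce well-defined commuting operators on $F$. These conditions are locally closed. By Theorem \ref{thm:BS}(a) the functor is representable on each chart, and finitely many charts suffice.

The quotient $H^0(\Oc(n))^r\to\Gamma(F(n))$ defines a map from the glued scheme to a projective variety. It is injective on points, since any two sheaves lie in a common chart. The glued scheme is also the image of the variety of full flags of quotients, which is a tower of projectivizations of coherent sheaves. So it is proper, and the map is a closed embedding.

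(b) Isomorphisms of sheaves form locally closed subvarieties of spaces $\ul M$, so the diagonal is quasi-affine. Over $\Coh^n$, the variety $\Quot^n_r$ is open in $\ul{\Gamma(F)}^{\,r}$. Its complement has codimension $\ge r-n+1$ in each fibre. This gives approximations. The stack of sheaves with a composition series is proper over $\Coh^n$ and maps to $Y^n$. Its image in $\Coh^n\times\Sym^nY$ is proper and bijective over $\Coh^n$, so it is the graph of a morphism.

(c) Locally on the base, the supports lie in an affine open subset of $X$, which we embed in an affine space. The sheaf $F$ is perfect on this affine space, by the Koszul resolution. The embedding is a derived local complete intersection, so $F$ is pseudo-coherent on $X$. Its Tor-amplitude can be read on the fibres, which are regular of dimension $2$. Hence $F$ is perfect on $X$. Therefore $\RHom_X(F,E)$ is perfect over the Witt vectors and commutes with base change. The amplitude and $\chi$ are computed on fibres.
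\end{proof}

\subsection{The COHA as an algebra}
Put $\Coh=\bigsqcup_n\Coh^n(X)$, and let $\SES$ classify exact sequences $0\to E\to G\to F\to0$. We have the induction diagram
\[
\Coh\times_B\Coh\xleftarrow{\ q\ }\SES\xrightarrow{\ \rho\ }\Coh,\qquad q=(E,F),\quad\rho=G.
\]
The map $\rho$ is projective, since $\Oc_X$-linear quotients of $G$ are closed among the finite quotients of $\Gamma(G)$. The map $q$ is $V(K,0)$ for $K=\RHom(F,E)[1]$. For $B$ a point we define a product on $R(X)=H^\BM_\bullet(\Coh)$ by
\[
a*b=\rho_*\bigl([K,0]\circ(a\times b)\bigr).
\]

For an ideal $I$ of finite colength, the complex $\RHom(I,F)$ has amplitude $[0,1]$, and its $\chi$ is the length of $F$. The surjections $I\to F$ form an open substack of $V(\RHom(I,F),0)$. Taking the kernel is a proper map from this substack to the Hilbert scheme. So the same formula lets $R(X)$ operate on $\bigoplus_nH^\BM_\bullet(\Hilb^n(X))$ by \emph{Hecke operators}.

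\begin{thm}\label{thm:alg}
The product is associative, and the Hecke operators define a left module.
\end{thm}

\begin{proof}
Let $\on{FILT}$ classify sheaves with a filtration whose successive quotients are $E_1,E_2,E_3$. Put $K_{ij}=\RHom(E_j,E_i)[1]$. By base change, each of the two triple products is a pullback to $\on{FILT}$ followed by the proper pushforward to $\Coh$. We must compare the two classes in $H_0(\on{FILT}/\Coh^3)$.

Let $T=V(K_{12}\oplus K_{23},0)$. It carries extensions $E_{12},E_{23}$ with classes $e_{12},e_{23}$. The stack $\on{FILT}$ classifies null-homotopies of $c=e_{12}e_{23}$, so it is $V(K_{13},c)$ over $T$. Apply Proposition \ref{prop:vir}(b) to the triangles
\[
K_{13}\to\RHom(E_3,E_{12})[1]\to K_{23},\qquad K_{13}\to\RHom(E_{23},E_1)[1]\to K_{12}
\]
and to the direct sum $K_{12}\oplus K_{23}$. We find that both classes equal $[K_{13},c]\circ[K_{12}\oplus K_{23},0]$. A change of sign in $c$ has no effect, by Proposition \ref{prop:vir}(a).

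For the module, take $E_3=I[1]$ and restrict to the open substack of surjections.
\end{proof}

The classes used are bivariant, and all maps commute with supports. So for $B$ a point, $\mathcal R=\pi_*\omega_{\Coh}$ is an algebra in the derived category of $\Sym Y=\bigsqcup_n\Sym^nY$, with the tensor structure given by addition of cycles. Likewise $\mathcal H=\pi_*\omega_{\Hilb}$ is a module over it, up to shifts. For general $B$ we get products on the relative homology of sheaves with prescribed supports, compatible with base change.

\section{The local COHA}\label{sec:loc}

\subsection{The Jordan stratification}
For a family $X$, let $f:C^n\to Y$ and $h:H^n\to Y$ be the pullbacks of $\Coh^n$ and $\Hilb^n$ along $z\mapsto nz$.

\begin{prop}\label{prop:lisse}
The cohomology sheaves of $f_!\Lambda$ and $h_!\Lambda$ are lisse and vanish in odd degrees. For $n\ge1$, the top cohomology sheaf of $f_!\Lambda$ lies in degree $-2$ and is canonically isomorphic to $\Lambda$.
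\end{prop}

\begin{proof}
After base change to an open subset of $Y$, we may assume that the support is a section $z:B\to Y$. We may also choose functions $x,y$ which complete the $g_i$ to a basis of $\m_z/\m_z^2$. Near $z$, consider the derived zero loci
\[
X_2=X,\qquad X_1=\{y=0\},\qquad X_0=\{x=y=0\}=\Spec A.
\]
Let $C^n_d$ be the stack of sheaves of length $n$ on $X_d$ supported at $z$. Thus $C^n_0=BGL_n\times B$. As in Proposition \ref{prop:coh}(c), the complexes $\RHom_{X_d}$ have amplitude $[0,d]$.

Let $d\in\{1,2\}$ and let $s$ be the equation of $X_{d-1}$ in $X_d$. For a partition $\lambda$ of $n$, let $C_d^\lambda$ be the locally closed locus where $s^{i-1}M/s^iM$ has length $\lambda_i$ for all $i$. Put $\lambda'=(\lambda_2,\lambda_3,\dots)$. By Lemma \ref{lem:fin}(b) we have a morphism
\begin{equation}\label{eq:step}
C^\lambda_d\to C_d^{\lambda'}\times_BC_{d-1}^{\lambda_1-\lambda_2},\qquad M\mapsto(N,L)=\bigl(sM,\ \ker(M/sM\xrightarrow{s}sM/s^2M)\bigr).
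\end{equation}
We rebuild $M$ from $(N,L)$ in two steps.

First choose an extension $0\to L\to\overline M\to N/sN\to0$ on $X_{d-1}$. This step is $V(K_1,0)$ for $K_1=\RHom_{X_{d-1}}(N/sN,L)[1]$.

Then choose an extension $M$ of $\overline M$ by $N$ on $X_d$ in which $s$ induces the given map $\overline M\to N/sN$. Any such extension satisfies $sM=N$. Let $N[s]$ be the kernel of $s$ on $N$. Adjunction gives
\[
\RHom_{X_d}(\overline M,N)[1]=\RHom_{X_{d-1}}\bigl(\overline M,\on{cone}(s:N\to N)\bigr),
\]
and the cone is an extension of $N/sN$ by $N[s][1]$. So this step is $V(K_2,c)$ for some $c$, where $K_2=\RHom_{X_{d-1}}(\overline M,N[s])[1]$.

Both $K_1$ and $K_2$ have amplitude $[-1,0]$. By Proposition \ref{prop:vir}(c), the $!$-pushforward of $\Lambda$ along \eqref{eq:step} is an even shift of $\Lambda$. By induction, $f_!\Lambda$ is an iterated extension of evenly graded constant complexes. This proves the first assertion for $f$.

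For $d=1$ we have $\chi(K_1)+\chi(K_2)=\lambda_2^2-2\lambda_1\lambda_2$. So $C_1^\lambda$ has relative dimension $-\sum\lambda_i^2$, and $C_1^m$ has relative dimension $-m$. For $d=2$ both Euler characteristics vanish, so $C_2^\lambda$ has relative dimension $-\lambda_1$. The top cohomology therefore comes from $\lambda=(1^n)$ alone, and the maps \eqref{eq:step} identify it with $H_c^{-2}(B\mathbb G_m)=\Lambda$.

This identification uses only $y$. Two choices $y,y'$ belong to the family $[a]y+[a']y'$, where $(a,a')$ runs through a fibrewise dense open subset of $\A^2\times B$. The sheaf is lisse and this subset has connected fibres, so the two identifications agree.

For $h$ we use the same strata. Now $M$ has a generator $m$, and we take $ym$ as the generator of $N$. The quotient $\overline M$ is $\Oc_{X_1}/x^{\lambda_1}$, and its map to $N/yN$ is determined. So $(M,m)$ is rebuilt by the second step above, followed by the choice of $m$ in a torsor under $\ul{N[y]}$. We conclude as before.
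\end{proof}

\subsection{Generators and their commutators}
Proposition \ref{prop:lisse} gives a class $\theta_n\in H_{-2}(C^n/Y)$. Put
\[
\theta_{n,i}=c_1(\det\Gamma(F))^i\cap\theta_n\in H_{-2-2i}(C^n/Y),\qquad n\ge1,\ i\ge0.
\]
These classes commute with base change. For $z\in Y(k)$ we have the \emph{local COHA} and its module
\[
R_z=\bigoplus_nH^\BM_\bullet(C^n_z),\qquad H_z=\bigoplus_nH_\bullet^\BM(H^n_z).
\]
They depend only on the completed local ring at $z$ of the fibre of $X$.

Fix $a=\theta_{m,i}$ and $b=\theta_{n,j}$, and put $e=4+2i+2j$. Pull back $\Coh^{m+n}$ to $Y\times_BY$ along $(z_1,z_2)\mapsto mz_1+nz_2$. Let $\mathcal F$ be the $!$-pushforward of $\Lambda$ from this pullback to $Y\times_BY$. The products $a*b$ and $b*a$ are morphisms $\mathcal F\to\Lambda[e]$. Let $\Delta$ be the diagonal.

\begin{lem}\label{lem:kappa}
The commutator $a*b-b*a$ factors through a canonical morphism
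\[
\kappa(a,b):\Delta_*\Delta^*\mathcal F\to\Lambda[e],
\]
compatible with base change. In particular, the $\theta_{n,i}$ commute in $R_z$.
\end{lem}

\begin{proof}
Let $r:C^m\times_BC^n\to Y\times_BY$ be the projection, and let $\jmath$ be the inclusion of the locus $z_1\ne z_2$. Let $q,q'$ be the two stacks of extensions over $C^m\times_BC^n$, one for each order. Over the locus $z_1\neq z_2$, both $q$ and $q'$ are isomorphisms, both virtual classes are $1$, and both middle terms are the direct sum. So we have a map
\[
\jmath_!\Lambda\to q_!\Lambda\oplus q'_!\Lambda,
\]
which is killed by the difference of the virtual classes. That difference factors through the cone $\mathcal L$ of this map. The factorization is unique, because $\Hom(\jmath_!\Lambda[1],\Lambda)=0$.

Pullback along the two proper maps $\rho$ gives a commutative square of complexes, and hence a map
\[
\Delta_*\Delta^*\mathcal F=\on{cone}(\jmath_!\jmath^*\mathcal F\to\mathcal F)\to r_!\mathcal L.
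\]
We define $\kappa$ as its composite with $r_!\mathcal L\to r_!\Lambda$ and $a\times b:r_!\Lambda\to\Lambda[e]$.

For the last assertion, let $B$ be a point and restrict to $\{z\}\times Y$. The point $z$ is not isolated in $Y$. So any morphism from a skyscraper complex at $z$ to a shift of $\Lambda$ vanishes on the stalk at $z$.
\end{proof}

\subsection{Deformation to equal characteristic}\label{sec:def}
Let $X\subset\PP^N_W$ be an arithmetic surface. Let $J\to\PP^N_k$ be the variety of idempotent matrices of rank one. It is affine, and it is a bundle of affine spaces over $\PP^N_k$. Fix an affine variety $P=\Spec A$ with a map to $J\times_{\PP^N}Y$. The constant family $X_P$ then has a section $z:P\to P\times Y$.

\begin{prop}\label{prop:def}
There are a smooth $W(A)$-scheme $Z$ of relative dimension $2$, with a section and a function $t$ vanishing on it, such that the following holds near the section. The locus
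\[
\mathcal X=\{p=[u]t\}\subset Z
\]
is a family of surfaces over $P\times\A^1_u$. Its restriction to $u=1$ is $(X_P,z)$. Its restriction to $u=0$ is the smooth $A$-scheme $Z_k=Z\otimes A$.
\end{prop}

\begin{proof}
Lift the idempotent to $W(A)$. This identifies a neighbourhood of $z$ in $\PP^N_{W(A)}$ with $\Spec\Sym(\mathcal V)$, for a projective module $\mathcal V$ of rank $N$. The ideal of $z$ is $\m=(p,\mathcal V)$. Let $I$ be the ideal of the closure of $X_P$. Since $X$ is regular, $I/\m I$ is a subbundle of rank $N-1$ in
\[
\m/\m^2=Ap\oplus\mathcal V/p\mathcal V.
\]
Lift $I/\m I$ to a projective $W(A)$-module $E$ with a map $g:E\to I$. Near $z$, the scheme $X_P$ is the derived zero locus of $g$.

Write $g=pc+g_+$, where $c:E\to W(A)$ and $g_+$ has no constant term. Define $Z$ in $\Spec\Sym(\mathcal V)[t]$ by the equations
\[
tc+g_+=0.
\]
Their linear part modulo $p$ is the inclusion $I/\m I\to\m/\m^2$, with $t$ in place of $p$. So $Z$ is smooth of relative dimension $2$ near the origin. The additional equation $p-[u]t$ is independent of the others modulo the square of the maximal ideal, since it alone involves $p$. Thus Definition \ref{def:fam} holds along the section, hence near it. The fibres at $u=1$ and $u=0$ are as stated.
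\end{proof}

The special fibre of $\mathcal X$ is $\{ut=0\}\subset Z_k\times\A^1$. Near the section, the divisor $\{t=0\}\subset Z_k$ is $P\times X_k$.

\subsection{The structure of the local COHA}

\begin{thm}\label{thm:local}
Let $z$ be a closed point of the special fibre of an arithmetic surface. Then $R_z$ is the polynomial algebra on the $\theta_{n,i}$. The module $H_z$ is free over the polynomial algebra on the $\theta_{n,0}$, with generator $1\in H_0^\BM(H^0_z)$.
\end{thm}

\begin{proof}
In any family of surfaces, the $R_z$ and $H_z$ are the stalks of lisse sheaves on $Y$, by Proposition \ref{prop:lisse}. The product and the action are maps of sheaves, and the $\theta_{n,i}$ are global sections. So the set of points $z$ at which the theorem holds is a union of connected components of $Y$. By Proposition \ref{prop:def}, with $P$ a point, it is enough to treat the ring $k[[x,y]]$.

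The constructions above have classical counterparts for smooth surfaces over an ordinary $\mathbb Z[1/\ell]$-scheme, with vector bundles in place of finite modules and the same proofs. Over $k$ their perfections are the objects we have defined. Over $\C$ they give the algebra of \cite{KV}. We apply the classical form of Proposition \ref{prop:lisse} to the origin of $\A^2$ over the ordinary base $\Spec W$. This reduces the theorem to characteristic zero, hence to $S=\A^2_\C$.

The classes $\theta_{n,i}$ define a morphism $\mathcal G\to\mathcal R$, where
\begin{equation}\label{eq:G}
\mathcal G=\bigoplus_{n\ge1,\ i\ge0}(\Delta_n)_*\omega_S[-2-2i],\qquad\Delta_n(z)=nz.
\end{equation}
The symmetrized product extends it to $\sigma:\Sym(\mathcal G)\to\mathcal R$. We claim that $\sigma$ is an isomorphism.

We use the following result of \cite[\S6]{KV}. Restriction to two disjoint balls makes $R(\A^2_\C)$ a connected cocommutative Hopf algebra. Its space of primitive elements has one basis vector in each length $n\ge1$ and degree $2-2i$, $i\ge0$. For $i=0$ this vector is the fundamental class $\theta_n\circ[S]$ of the one-point sheaves.

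Each class $\theta_{n,i}\circ[S]$ is primitive, because it is supported on one-point sheaves. It is non-zero, because the centre of $GL_n$ acts trivially on commuting matrices, so that their equivariant homology is free over $\Lambda[c_1]$. Hence these classes form a basis of the primitive elements, and $\sigma$ is an isomorphism on global sections.

Both complexes are equivariant for dilations, so their global sections agree with their stalks at the cycles $n\cdot0$. By translation, $\sigma$ is an isomorphism on the stalks at all cycles $nz$. Near a cycle $\sum n_iz_i$ with distinct $z_i$, it is the external product of its restrictions near the $n_iz_i$. This proves the claim. Taking costalks at the cycles $n\cdot0$ and using Lemma \ref{lem:kappa}, we obtain the assertion about $R_z$.

Let $\mathcal G_0=\bigoplus_n(\Delta_n)_*\omega_S[2n-2]$. The operators $\theta_{n,0}$, applied to $1$, define a map $\Sym(\mathcal G_0)\to\mathcal H$. By \cite{GS}, in each length $n$ its source and target are abstractly isomorphic. After a common shift, both are sums of simple perverse sheaves, one on the closure of each stratum $\{\sum\lambda_iz_i\}$ of $\Sym^nS$. On that stratum our map is given by the product of the fundamental classes of the punctual Hilbert schemes, so it is non-zero on the corresponding summand. It is therefore an isomorphism, and we take costalks again.
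\end{proof}

\section{The COHA of $X$ and the intersection form}\label{sec:glob}

\subsection{Statement of results}
Let $X$ be an arithmetic surface. For $\alpha\in H^\BM_\bullet(Y)$, let $\theta_{n,i}(\alpha)\in R(X)$ be the pushforward of $\theta_{n,i}\circ\alpha$. Let $\Theta$ be the vector space with basis the symbols $\theta_{n,i}$, of length $n$ and degree $-2-2i$. Symmetric algebras and commutators are taken in the super sense.

\begin{thm}\label{thm:pbw}
The symmetrized product is an isomorphism of bigraded vector spaces
\[
\Sym\bigl(H^\BM_\bullet(Y)\otimes\Theta\bigr)\xrightarrow{\ \sim\ }R(X).
\]
\end{thm}

Suppose that $X$ is projective and connected, so that $Y$ is connected. For irreducible components $C,C'$ of $X_k$, put $[C]\cdot[C']=(C\cdot C')[\mathrm{pt}]$, using the intersection number on $X$. Declare all other products in $H_\bullet(Y)$ to be zero.

\begin{thm}\label{thm:env}
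There are non-zero constants $\gamma_n$, independent of $X$ and $p$, with the following property. For projective connected $X$, the algebra $R(X)$ is generated by the elements $D_{n,i}(\alpha)=\gamma_nn^{-i}\theta_{n,i}(\alpha)$, linear in $\alpha$, with defining relations
\begin{equation}\label{eq:rel}
[D_{m,i}(\alpha),D_{n,j}(\beta)]=(in-jm)\,D_{m+n,\,i+j-1}(\alpha\cdot\beta).
\end{equation}
Thus $R(X)$ is an enveloping algebra. It is supercommutative if and only if $X_k$ is irreducible.
\end{thm}

\begin{thm}\label{thm:hilb}
For any arithmetic surface, the symmetrized products of the operators $\theta_{n,0}(\alpha)$, applied to $1$, give an isomorphism
\[
\Sym\Bigl(\bigoplus_{n\ge1}H^\BM_\bullet(Y)\,\theta_{n,0}\Bigr)\xrightarrow{\ \sim\ }\bigoplus_{n\ge0}H^\BM_\bullet(\Hilb^n(X)).
\]
With $b_j=\dim H_j^\BM(Y)$, we therefore have
\[
\sum_{n,j}\dim H_j^\BM(\Hilb^n(X))\,q^jt^n=\prod_{n\ge1}\frac{(1+q^{2n-1}t^n)^{b_1}}{(1-q^{2n-2}t^n)^{b_0}(1-q^{2n}t^n)^{b_2}}.
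\]
\end{thm}

\subsection{Proof of Theorems \ref{thm:pbw} and \ref{thm:hilb}}\label{sec:pbw}
Define $\mathcal G$ by \eqref{eq:G} with $Y$ in place of $S$. The map of Theorem \ref{thm:pbw} is obtained from $\sigma:\Sym(\mathcal G)\to\mathcal R$ by taking global sections. So it is enough to show that $\sigma$ is an isomorphism on costalks.

Addition of cycles is finite. Hence the sum of the costalks at all closed points of $\Sym Y$ is a symmetric monoidal functor. It takes $\mathcal G$ to $\bigoplus_z\Theta$. It takes $\mathcal R$ to the restricted tensor product of the algebras $R_z$, since $\RHom$ vanishes between sheaves with disjoint supports. The resulting map is an isomorphism by Theorem \ref{thm:local}.

The same argument applies to $\Sym(\mathcal G_0)\to\mathcal H$. The operator $\theta_{n,0}(\alpha)$ has degree $\deg\alpha+2n-2$, which gives the product formula. \qed

This proof also applies to smooth complex surfaces.

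\subsection{The commutator as a multiple of a Thom class}
Fix $a=\theta_{m,i}$ and $b=\theta_{n,j}$. Let $e_\nu\in H_\bullet(C^{m+n}/Y)$ run through the ordered monomials in the $\theta$'s of total length $m+n$. By Theorem \ref{thm:local} they identify $\Delta^*\mathcal F$ with a sum of shifted constant sheaves. So the morphism of Lemma \ref{lem:kappa} has an expansion
\[
\kappa(a,b)=\sum_\nu\kappa_\nu e_\nu,\qquad\kappa_\nu\in H^\bullet_\Delta(Y\times Y),
\]
which is finite for reasons of degree. It follows that
\begin{equation}\label{eq:comm}
[a(\alpha),b(\beta)]=\sum_\nu e_\nu\bigl(\kappa_\nu\cap(\alpha\times\beta)\bigr).
\end{equation}
The same expansion exists for smooth surfaces over a field and for the family $\mathcal X$ of \S\ref{sec:def}, and it commutes with base change.

For a smooth surface $S$, purity gives $\kappa_\nu=\tau c_\nu$, where $\tau$ is the Thom class of the diagonal and $c_\nu\in H^\bullet(S)$. The degree zero part $c_\nu^0$ is a universal constant. Indeed, it can be computed with $z_1$ fixed and $z_2$ in a neighbourhood of $z_1$. Choose \'etale coordinates on this neighbourhood which vanish only at $z_1$. They identify all the stacks in Lemma \ref{lem:kappa} with pullbacks of those for $\A^2$. The classical construction over $\Spec W$ then shows that $c_\nu^0$ is the same for $k$ and for $\C$.

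Now let $X$ be a projective arithmetic surface. Take $P=J\times_{\PP^N}Y$ in \S\ref{sec:def}. This variety is affine, and it is a bundle of affine spaces over $Y$. Hence
\[
H^\bullet(P)=H^\bullet(Y),\qquad H^\bullet_z(P\times Y)=H^\bullet_\Delta(Y\times Y).
\]
Let $\tau\in H^4_\Delta(Y\times Y)$ be the restriction to $\{t=0\}$ of the Thom class of the section $z$ in $Z_k$.

\begin{prop}\label{prop:thom}
We have $\kappa_\nu=\tau c_\nu$, where $c_\nu\in H^\bullet(Y)$ has degree zero part $c_\nu^0$.
\end{prop}

\begin{proof}
Form $\kappa_\nu$ for the family $\mathcal X$, with $z_1$ on the section. It is a cohomology class on $\{ut=0\}$ with support in the section $P\times\A^1$. Restrict it to $\{t=0\}\times\A^1$. By excision and homotopy invariance, its values at $u=1$ and $u=0$ agree.

The value at $u=1$ is the class $\kappa_\nu$ of $X$. The value at $u=0$ is the restriction of the class $\kappa_\nu$ of the smooth family $Z_k\to P$. That class lies in $H_z^\bullet(Z_k)$, which is free over $H^\bullet(P)$ on the Thom class. Restricting to a point of $P$ identifies the degree zero part of its coefficient with $c_\nu^0$.
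\end{proof}

\begin{lem}\label{lem:int}
For $\alpha,\beta\in H_\bullet(Y)$ we have $\tau\cap(\alpha\times\beta)=\alpha\cdot\beta$.
\end{lem}

\begin{proof}
Both sides vanish unless $\alpha,\beta\in H_2(Y)$. Let $C\ne C'$ be components of $X_k$. Then $\tau\cap[C\times C']$ is a sum of contributions from the points $z\in C\cap C'$.

At such a point $X_k$ is singular, so its tangent space is that of $Z_k$. Let $x,y$ generate the maximal ideal of $z$ in $X_k$, and choose a local section of $P\to Y$. The functions $x(z_2)-x(z_1)$ and $y(z_2)-y(z_1)$ lift to \'etale coordinates on $Z_k$ along the section. So near $(z,z)$ the class $\tau$ is the pullback, by these two functions, of the class of the origin in $\A^2$. The contribution of $z$ is therefore the intersection number of the two plane curve germs defined by $C$ and $C'$. This is the length of $\Oc_{C\cap C',z}$, as required.

Next, near the section, $P\times X_k$ is the relative Cartier divisor $t=0$ in $Z_k$. So capping its relative fundamental class with $\tau$ gives the pullback to the section of $c_1(\Oc(\on{div}t))$, which is zero. Hence $\tau\cap([C]\times[X_k])=0$. We also have $C\cdot X_k=0$. Since $C$ occurs in $X_k$ with non-zero multiplicity, the self-intersections agree too.
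\end{proof}

\subsection{Proof of Theorem \ref{thm:env}}
The class $\alpha\cdot\beta$ has degree zero. So \eqref{eq:comm}, Proposition \ref{prop:thom} and Lemma \ref{lem:int} give
\begin{equation}\label{eq:final}
[a(\alpha),b(\beta)]=\sum_\nu c_\nu^0\,e_\nu(\alpha\cdot\beta).
\end{equation}
We evaluate the constants on a complex abelian surface $S$.

The result of \cite{MMSV}, in the case of vanishing Chern classes, is that $R(S)$ is the enveloping algebra of a Lie superalgebra spanned by elements $D_{n,i}(\alpha)$. These are linear in $\alpha\in H_\bullet(S)$ and otherwise independent, and they satisfy \eqref{eq:rel} for the intersection product of $S$. In length one, $D_{1,i}(\alpha)=\gamma_1\theta_{1,i}(\alpha)$, where the sign $\gamma_1=\pm1$ depends on the convention for the order of the product.

We first compare the generators in all lengths. Take $a=\theta_{1,1}$ and $b=\theta_{n,0}$ in \eqref{eq:comm}. Every $e_\nu$ has degree $\le-2$, with equality only for $\theta_{n+1,0}$. Comparing degrees, we find that $[\theta_{1,1}([S]),\theta_{n,0}(\alpha)]$ is a constant multiple of $\theta_{n+1,0}(\alpha)$. On the other hand,
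\[
[D_{1,1}([S]),D_{n,0}(\alpha)]=nD_{n+1,0}(\alpha).
\]
By induction, $D_{n,0}=\gamma_n\theta_{n,0}$ with $\gamma_n\neq0$.

Cap product with $c_1(\det\Gamma(F))$ is a derivation $\partial$ of $R(S)$, because the determinant is multiplicative. It sends $\theta_{n,i}$ to $\theta_{n,i+1}$. The rule $D_{n,i}\mapsto nD_{n,i+1}$ is a derivation of the bracket \eqref{eq:rel}. It agrees with $\partial$ in length one, and the elements of length one generate the Lie superalgebra. So the two derivations coincide, and $D_{n,i}=\gamma_nn^{-i}\theta_{n,i}$ in $R(S)$.

Now put $\alpha=[S]$ and $\beta=[\mathrm{pt}]$ in \eqref{eq:comm}. We get
\[
[a([S]),b([\mathrm{pt}])]=\sum_\nu c_\nu^0\,e_\nu([\mathrm{pt}]).
\]
The $e_\nu([\mathrm{pt}])$ are the monomials in the classes $\theta_{n,i}([\mathrm{pt}])$, so they are linearly independent by \S\ref{sec:pbw}. Thus the relation \eqref{eq:rel} in $R(S)$ determines all the $c^0_\nu$. Substituting them in \eqref{eq:final} proves \eqref{eq:rel} in $R(X)$.

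Triple products in $H_\bullet(Y)$ vanish, so \eqref{eq:rel} defines a two-step nilpotent Lie superalgebra $\mathfrak g=H_\bullet(Y)\otimes\Theta$. We have obtained a homomorphism $U(\mathfrak g)\to R(X)$. Its composite with the symmetrization isomorphism $\Sym(\mathfrak g)\to U(\mathfrak g)$ is the isomorphism of Theorem \ref{thm:pbw}. Hence $U(\mathfrak g)\simeq R(X)$.

Finally, the radical of the intersection form on $H_2(Y)$ is spanned by $[X_k]$. So the form vanishes exactly when $X_k$ is irreducible. \qed

\begin{thebibliography}{MMSV}
\bibitem[Ba]{Ba} K. Bando, \emph{Derived Satake category and affine Hecke category in mixed characteristics}, preprint, 2023.
\bibitem[BS]{BS} B. Bhatt, P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem[D]{D} B. Davison, \emph{Affine BPS algebras, W algebras, and the cohomological Hall algebra of $\A^2$}, arXiv:2209.05971.
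\bibitem[DM]{DM} B. Davison, S. Meinhardt, \emph{Cohomological Donaldson--Thomas theory of a quiver with potential and quantum enveloping algebras}, Invent. Math. 221 (2020).
\bibitem[ES]{ES} G. Ellingsrud, S. A. Str{\o}mme, \emph{On the homology of the Hilbert scheme of points in the plane}, Invent. Math. 87 (1987).
\bibitem[GS]{GS} L. G\"ottsche, W. Soergel, \emph{Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces}, Math. Ann. 296 (1993).
\bibitem[Gr]{Gr} I. Grojnowski, \emph{Instantons and affine algebras I: the Hilbert scheme and vertex operators}, Math. Res. Lett. 3 (1996).
\bibitem[HM]{HM} C. Heyer, L. Mann, \emph{6-functor formalisms and smooth representations}, arXiv:2410.13038.
\bibitem[KV]{KV} M. Kapranov, E. Vasserot, \emph{The cohomological Hall algebra of a surface and factorization cohomology}, J. Eur. Math. Soc. 25 (2023).
\bibitem[L]{L} G. Lustig, \emph{\"Uber die Zetafunktion einer arithmetischen Mannigfaltigkeit}, Math. Nachr. 14 (1955).
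\bibitem[MMSV]{MMSV} A. Mellit, A. Minets, O. Schiffmann, E. Vasserot, \emph{Coherent sheaves on surfaces, COHAs and deformed $W_{1+\infty}$-algebras}, arXiv:2311.13415.
\bibitem[N]{N} H. Nakajima, \emph{Heisenberg algebra and Hilbert schemes of points on projective surfaces}, Ann. of Math. 145 (1997).
\bibitem[S]{S} O. Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016).
\bibitem[Z]{Z} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).
\end{thebibliography}

\end{document}
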